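\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bfa}{{\boldsymbol a}}
\newcommand{\bfm}{{\boldsymbol m}}
\newcommand{\bfs}{{\boldsymbol s}}
\newcommand{\bfx}{{\boldsymbol x}}

\title[Variation of non-ample canonical heights]
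{On the variation of canonical heights attached to non-ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37P30; Secondary: 11G50, 14J28, 14J42, 37P55}
\keywords{canonical height; dynamical degree; specialization; K3 surface}

\begin{document}

\begin{abstract}
Let $f$ be a surjective endomorphism of a smooth projective variety~$X$
over the function field of a curve~$B$ defined over a number field, and
let $D$ be a real divisor class with $f^*D=\beta D$ and $\beta>1$. Call
and Silverman asked whether the fiberwise canonical height
$t\mapsto\hhat_t(P_t)$ of a section~$P$ is a Weil height on~$B$, up to a
bounded function. We prove that it is for every automorphism of positive
entropy of a K3 surface, an Enriques surface, or a hyperk\"ahler variety.
For arbitrary $X$, $f$, and~$D$, with no positivity assumption, we prove
that it is a Weil height up to
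$O\bigl(h_B(t)^{1-\log\beta/\log\delta_f+\epsilon}\bigr)$, where
$\delta_f$ is the dynamical degree. It follows that
$\hhat_t(P_t)=\hhat(P)h_B(t)+O\bigl(\sqrt{h_B(t)}\bigr)$ for all of the
canonical heights that Kawaguchi and Silverman attach to algebraic
equivalences $f^*D\equiv\beta D$ with $\beta>\sqrt{\delta_f}$.
\end{abstract}

\maketitle

\section*{Introduction}

A theorem of Tate~\cite{Tate} says that the N\'eron--Tate height of a
section of an elliptic surface, computed fiber by fiber, is a Weil height
on the base curve. Silverman~\cite{SilK3} found canonical heights of a
different sort on certain K3 surfaces. They come from an automorphism,
and they belong to real divisor classes that are nef but not ample, or
even big. Call and Silverman~\cite{CS} placed both constructions in one
framework and studied how the resulting heights vary in families. This
article is about the non-ample part of that problem.

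The following notation stays in force throughout.
\begin{description}
\item[$K$] A number field.
\item[$B$, $k$] A smooth, projective, geometrically connected curve
  over~$K$, and its function field $k=K(B)$.
\item[$X$, $f$] A smooth, projective, geometrically connected variety
  over~$k$, and a surjective morphism $f:X\to X$.
\item[$\delta_f$] The dynamical degree of~$f$, i.e., the spectral radius
  of~$f^*$ on $\NS(X_{\bar k})_\RR$.
\item[$P$, $P_n$] A point of~$X(k)$, and its iterates $P_n=f^n(P)$.
\item[$B^\circ$] A non-empty open subset of~$B$ over which our data
  spread out, with smooth fibers. A subscript~$t$ denotes specialization
  at $t\in B^\circ$.
\item[$h_B$, $h_B^+$] A Weil height on~$B$ for a divisor of degree one,
  and $\max\{h_B,1\}$.
\end{description}

\begin{definition}
An \emph{eigenclass} is a non-zero $D\in\Pic(X)_\RR$ such that
$f^*D=\beta D$ for some real $\beta>1$. Its \emph{canonical height} on
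the fiber over $t\in B^\circ(\Kbar)$ is
\begin{equation}\label{eqn:def}
  \hhat_t(P_t)=\lim_{n\to\infty}\beta^{-n}h_{D_t}\bigl(f_t^n(P_t)\bigr).
\end{equation}
The same limit over~$k$, with heights normalized to be degrees of
divisors on~$B$, is written~$\hhat(P)$.
\end{definition}

Call and Silverman prove in~\cite[Theorem~4.1]{CS} that
\[
  \hhat_t(P_t)=\hhat(P)h_B(t)+o\bigl(h_B(t)\bigr),
\]
and the remark following that theorem asks for an analogue of Tate's
result.

\begin{question}[Call--Silverman]\label{question:CS}
Is there a real divisor~$E$ on~$B$ such that
$\hhat_t(P_t)=h_E(t)+O(1)$ for $t\in B^\circ(\Kbar)$?
\end{question}

Most work on this question treats ample classes or polynomial maps; see
for example~\cite{DM,FG,IngPoly,IngHenon,MY}. For non-ample eigenclasses
of general morphisms, the strongest estimates that we know are those of
Ingram~\cite[Theorem~3 and Section~3]{Ing}, and they require $B=\PP^1$.
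For Silverman's K3 heights he obtains the error term
$O(h_B(t)^{1/2+\epsilon})$. More generally he obtains the exponent
$1+\epsilon-\log\beta/(2\log\rho)$, where $\rho$ is the spectral radius
of~$f^*$ on a stable lattice generated by semiample classes whose real
span contains~$D$. If the lattice contains an ample class, then
$\rho=\delta_f$.

Our first result answers Question~\ref{question:CS} for Silverman's
heights and for their generalizations in~\cite{Kaw,LS}, over any base
curve and with arbitrary bad fibers.

\begin{theorem}\label{theorem:K3}
Let $f$ be an automorphism with $\delta_f>1$. Suppose that geometrically
$X$ is one of the following\textup:
\begin{enumerate}
\item[(a)] A K3 surface or an Enriques surface.
\item[(b)] A hyperk\"ahler variety.
\item[(c)] A surface with $H^1(X,\Ocal_X)=0$ and no $f$-periodic curves.
\end{enumerate}
Then for every eigenclass~$D$ and every $P\in X(k)$ there is a real
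divisor~$E$ on~$B_\Kbar$ of degree~$\hhat(P)$ such that
\[
  \hhat_t(P_t)=h_E(t)+O(1)\quad\text{for all $t\in B^\circ(\Kbar)$.}
\]
\end{theorem}

We deduce this from a criterion, Theorem~\ref{theorem:criterion}, which
also shows that the local terms of the error extend continuously over the
bad fibers. Our second result places no restriction on $X$, $f$, or~$D$.

\begin{theorem}\label{theorem:general}
Let $D$ be any eigenclass and let $P\in X(k)$. There is a real
divisor~$E$ on~$B_\Kbar$ of degree~$\hhat(P)$ such that for every
$\epsilon>0$,
\[
  \hhat_t(P_t)=h_E(t)
   +O\Bigl(h_B^+(t)^{\,1-\frac{\log\beta}{\log\delta_f}+\epsilon}\Bigr)
  \quad\text{for all $t\in B^\circ(\Kbar)$.}
\]
\end{theorem}

One always has $\beta\le\delta_f$; see Lemma~\ref{lemma:pic0}. In the
case $\beta=\delta_f$ the error is $O(h_B^+(t)^\epsilon)$, and this
covers every surface automorphism of positive entropy.

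Kawaguchi and Silverman~\cite[Theorem~5]{KS} showed that the
limit~\eqref{eqn:def} still exists when $f^*D$ is only algebraically
equivalent to~$\beta D$, provided that $\beta>\sqrt{\delta_f}$. This is
also the exact range in which the exponent in
Theorem~\ref{theorem:general} can be taken below~$\frac12$.

\begin{corollary}\label{corollary:KS}
Let $D\in\Pic(X)_\RR$ satisfy $f^*D\equiv\beta D$ in
$\NS(X_{\bar k})_\RR$, with $\beta>\sqrt{\delta_f}$. Then
\[
  \hhat_t(P_t)=\hhat(P)h_B(t)+O\Bigl(\sqrt{h_B^+(t)}\Bigr)
  \quad\text{for all $t\in B^\circ(\Kbar)$.}
\]
\end{corollary}

We stress that Question~\ref{question:CS} is not settled here for
arbitrary eigenclasses. Outside the scope of
Theorem~\ref{theorem:criterion} we prove only
Theorem~\ref{theorem:general}.

Our starting point is the method of~\cite{KS}. There one bounds the
height of the $n$th point of an orbit by $(\delta_f+\epsilon)^n$, and
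this bound controls a telescoping sum whose terms are unbounded. We apply
it to the germs of the sections~$P_n$ at a bad fiber. Their arithmetic
size is $O\bigl((\delta_f+\epsilon)^n\bigr)$, and as a result the $n$th
term of the telescoping sum differs from its geometric model by
$O\bigl(\min\{h_B^+(t),(\delta_f+\epsilon)^n\}\bigr)$. This gives
Theorem~\ref{theorem:general}. For Theorem~\ref{theorem:K3} we add to~$D$
a class that $f^*$ contracts. The sum is semiample, which lets us recover
enough positivity to compare each local error with its value at the bad
fiber. The product formula then makes those values summable.

\section{Remarks on the Statements}

\begin{remark}
Real coefficients are unavoidable. In Theorem~\ref{theorem:K3} the
number~$\beta$ is irrational, and replacing $P$ by~$f(P)$ multiplies
$\deg E$ by~$\beta$.
\end{remark}

\begin{remark}
The square root in Corollary~\ref{corollary:KS} cannot be improved in
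general. On a curve of positive genus, two heights of degree one can
already differ by that order of magnitude.
\end{remark}

\begin{remark}
Several ingredients have earlier sources. Ingram~\cite{Ing} also tracks
the arithmetic size of the sections~$P_n$, although he then uses
elimination theory where we use the Schwarz lemma. Jonsson and
Reschke~\cite{JR} used the product formula to bound the accumulated
approach of an orbit to an indeterminacy locus. Local error terms that
are summable, but not finitely supported, appear in~\cite{DM,MY}. The
averaging over hyperplanes in the appendix is a classical device of
Nevanlinna theory.
\end{remark}

\begin{remark}
One should expect an arithmetic input to be needed even at a single
place. DeMarco and Okuyama~\cite{DO} constructed families of maps
of~$\PP^1$ with complex coefficients whose local error term is unbounded.
\end{remark}

\section{Basic Properties of Local Heights in a Family}
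\label{section:local}

In this section we construct the divisor~$E$ and express the error as a
sum of local terms.

Let $M_K$ be the set of places of~$K$, with the usual absolute values
and weights $n_v=[K_v:\QQ_v]/[K:\QQ]$. We write $\|\cdot\|_v$ for the sup
norm on~$\CC_v^m$. Given functions $\phi_v$ on $B^\circ(\CC_v)$ and a
point $t\in B^\circ(\Kbar)$, we put
\[
  \Sigma(\phi)(t)=\sum_{v\in M_K}\frac{n_v}{[K(t):K]}
     \sum_{\iota:K(t)\hookrightarrow\CC_v}\phi_v\bigl(\iota(t)\bigr),
\]
where $\iota$ runs over the $K$-embeddings. The letter~$C$ and all
implied constants are independent of $v$, $n$, and~$t$.

Neither enlarging~$K$ nor shrinking~$B^\circ$ affects our theorems, so we
do both as needed and assume that $S=B\smallsetminus B^\circ$ lies
in~$B(K)$. For each $b\in S$ we fix a uniformizer $z=z_b\in k$ and a Weil
function $\lambda_b=(\lambda_{b,v})$ for the divisor~$b$, as
in~\cite[Chapter~2]{BG}. Thus $\Sigma(\lambda_b)$ is a Weil height
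for~$b$, the function $\lambda_{b,v}$ is continuous away from~$b$, and
$\lambda_{b,v}+\log|z|_v$ is continuous near~$b$. Near~$b$ we write
\[
  s=-\log|z|_v.
\]

\begin{lemma}\label{lemma:discs}
Fix finite sets $\Fcal\subset\Ocal(B^\circ)$ and
$\Fcal_b\subset\Ocal_{B,b}$ for $b\in S$. There are numbers $\gamma_v$,
equal to~$0$ outside a finite set of places that contains the archimedean
ones, and at least~$2$ on that set, and there are pairwise disjoint
neighborhoods $\Delta_{b,v}\subset B(\CC_v)$ of the points $b\in S$, with
the following properties.
\begin{enumerate}
\item[(a)] The function $z$ identifies $\Delta_{b,v}$ analytically with
  the open disc $|z|_v<e^{-\gamma_v}$.
\item[(b)] Each $\phi\in\Fcal_b$ is analytic on $\Delta_{b,v}$ and
  satisfies $\log|\phi|_v\le C\gamma_v$ there.
\item[(c)] We have $\lambda_{b,v}=s+O(\gamma_v)$ on $\Delta_{b,v}$, and
  $\lambda_{b,v}=O(\gamma_v)$ off $\Delta_{b,v}$.
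\item[(d)] Each $\phi\in\Fcal$ satisfies $\log|\phi|_v\le C\gamma_v$ off
  $\bigcup_b\Delta_{b,v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
After inverting finitely many primes, $B$ has a smooth projective model
in which the points of~$S$ are disjoint sections. We may assume that
$z_b$ is a local equation for the section~$b$, that the elements
of~$\Fcal_b$ are regular along it, that the elements of~$\Fcal$ are
regular off the sections, and that the model induces the~$\lambda_{b,v}$.
At the primes not inverted, take $\gamma_v=0$ and let $\Delta_{b,v}$ be
the residue class of~$b$.

At each of the finitely many other places, the inverse function theorem
gives (a) and~(b) once $\gamma_v$ is large. There (c) and~(d) only assert
boundedness. They hold because $\lambda_{b,v}$ is bounded outside any
neighborhood of~$b$, and $\log|\phi|_v\le C\sum_b|\lambda_{b,v}|+O(1)$
for $\phi\in\Fcal$.
\end{proof}

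Note that $s>\gamma_v$ on $\Delta_{b,v}$. Each proof below involves
finitely many fixed functions, and we always assume that these have been
put into $\Fcal$ and the~$\Fcal_b$.

Fix an embedding $X\subset\PP^N_k$. A \emph{frame} of degree $e\ge0$ is a
finite tuple~$\Phi$ of forms of degree~$e$ over~$k$ with no common zero
on~$X$. In particular, a non-zero vector over~$k$ is a frame of
degree~$0$. For $Q\in X(k)$ and $t\in B^\circ(\CC_v)$ we put
\[
  \ell_{\Phi,v}(Q)(t)=\log\|\Phi_t(\bfx)\|_v-e\log\|\bfx\|_v,
\]
where $\bfx$ is a coordinate vector of~$Q_t$. For $b\in B(\Kbar)$ we put
\[
  \ell_{\Phi,b}(Q)=e\ord_b\bfx-\ord_b\Phi(\bfx),
\]
where now $\bfx\in k^{N+1}$ is a coordinate vector of~$Q$, and the order
of a vector is the least order of an entry. We call a real linear
combination~$\psi$ of the~$\ell_\Phi$ \emph{admissible}. It has
components $\psi_v(Q)$ and~$\psi_b(Q)$.

\begin{lemma}\label{lemma:admissible}
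Let $\psi$ be admissible. After shrinking~$B^\circ$, the following hold
uniformly for $Q\in X(k)$.
\begin{enumerate}
\item[(a)] $\psi_b(Q)=0$ for $b\notin S$, and $\psi_b(Q)=O(1)$ for $b\in S$.
\item[(b)] $\psi_v(Q)=O(\gamma_v)$ off $\bigcup_b\Delta_{b,v}$.
\item[(c)] The function
  \[
    \tilde\psi_v(Q)=\psi_v(Q)-\psi_b(Q)\,s
  \]
  is $O(s)$ on $\Delta_{b,v}\smallsetminus\{b\}$, and it extends
  continuously to~$b$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat one frame. The Nullstellensatz gives identities
$x_i^{e'}=\sum_jG_{ij}\Phi_j$ on~$X$, with forms $G_{ij}$ over~$k$. Shrink
$B^\circ$ so that the coefficients of the $\Phi_j$ and~$G_{ij}$ are regular
on it. The triangle inequality bounds $\ell_\Phi$ from above in terms of
the coefficients of the~$\Phi_j$, and from below in terms of those of
the~$G_{ij}$. These coefficients have log absolute value at most
$C\gamma_v$ off the discs, and at most $Cs$ on the punctured discs. This
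gives all of the estimates.

Finally, choose coordinates $W\in\Ocal_{B,b}^{N+1}$ for~$Q$ with
$W(b)\ne0$, and let $Y=z^{-p}\Phi(W)$, where $p=\ord_b\Phi(W)$. Then
$Y(b)\ne0$ and
\begin{equation}\label{eqn:tilde}
  \tilde\ell_{\Phi,v}(Q)=\log\|Y\|_v-e\log\|W\|_v
\end{equation}
wherever $W$ is defined and non-zero. This proves continuity at~$b$.
\end{proof}

A \emph{principal} family is one of the form
$\bigl(\sum_jc_j\log|\phi_j|_v\bigr)_v$, with $c_j\in\RR$ and
$\phi_j\in k^*$ independent of~$v$. We write $\sim$ between two families
whose difference is principal outside a finite set of points. Let $\bfm$
be a tuple of sections generating a line bundle~$M$ on~$X$, and let
$Q\in X(k)$. A basis of the line~$M|_Q$ turns $\bfm(Q)$ into a vector
over~$k$, so $\log\|\bfm(Q)\|$ is well defined up to~$\sim$.

\begin{lemma}\label{lemma:relation}
Let the line bundles $M_j$ be generated by tuples~$\bfm_j$, and suppose
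that $\sum c_jM_j=0$ in $\Pic(X)_\RR$. After shrinking~$B^\circ$, there
is an admissible~$\psi$ such that for all $Q\in X(k)$ and
$t\in B^\circ(\Kbar)$,
\begin{gather*}
  \sum_jc_j\log\|\bfm_j(Q)\|\sim\psi(Q),\qquad
  \sum_jc_jh\bigl(\bfm_j(Q_t)\bigr)=\Sigma\bigl(\psi(Q)\bigr)(t),\\
  \sum_jc_jh\bigl(\bfm_j(Q)\bigr)=\sum_{b\in S}\psi_b(Q).
\end{gather*}
In the last formula $h$ is the height on projective space over~$k$.
\end{lemma}

\begin{proof}
A real relation is a real linear combination of relations that hold
in~$\Pic(X)$, so we may assume that we have one of the latter. Separating
signs and taking tensor products of tuples, we obtain two generating
tuples $\bfm'$ and~$\bfm''$ of a single line bundle~$M$. The sup norm is
multiplicative for tensor products.

For large~$e$, the bundle $\Ocal_X(e)\otimes M^{-1}$ is generated by a
tuple~$\bfa$, and every section of~$\Ocal_X(e)$ is given by a form. Then
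$\Phi'=\bfm'\otimes\bfa$ and $\Phi''=\bfm''\otimes\bfa$ are frames. We
spread everything out over~$B^\circ$ and take
\[
  \psi=\ell_{\Phi'}-\ell_{\Phi''}=\log\bigl(\|\bfm'\|/\|\bfm''\|\bigr).
\]
The three formulas follow from this expression and the definition of the
height.
\end{proof}

Now let $D$ be an eigenclass. Write $D=\sum a_iL_i$, where $L_i$ is
generated by a tuple~$\bfs_i$, and use $h_D=\sum a_i\,h\circ\bfs_i$ on
every fiber. Apply Lemma~\ref{lemma:relation} to the relation
$\sum a_i(f^*L_i-\beta L_i)=0$. From now on $\psi$ denotes the resulting
admissible function, so that
\[
  h_D\bigl(P_{n+1,t}\bigr)-\beta h_D\bigl(P_{n,t}\bigr)
  =\Sigma\bigl(\psi(P_n)\bigr)(t).
\]
Choose vectors over~$k$ representing the~$\bfs_i(P)$. They are frames of
degree~$0$, so $\eta=\sum a_i\log\|\bfs_i(P)\|$ is admissible. We include
in~$\Fcal_b$ the entries of each vector $z^{-\ord_b\bfs_i(P)}\bfs_i(P)$,
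together with the inverse of one entry that is a unit. Then
$\tilde\eta_v=O(\gamma_v)$ on~$\Delta_{b,v}$. Define
\begin{gather*}
  e_b=\eta_b+\sum_{n\ge0}\beta^{-n-1}\psi_b(P_n),\qquad
  E=\sum_{b\in S}e_b\,b,\\
  V_v=\eta_v+\sum_{n\ge0}\beta^{-n-1}\psi_v(P_n)
        -\sum_{b\in S}e_b\lambda_{b,v}.
\end{gather*}
We take $h_E=\Sigma\bigl(\sum e_b\lambda_b\bigr)$.

\begin{proposition}\label{proposition:telescope}
We have $\deg E=\hhat(P)$ and
\[
  \hhat_t(P_t)-h_E(t)=\Sigma(V)(t)\quad\text{for all $t\in B^\circ(\Kbar)$.}
\]
The function $V_v$ is continuous on $B^\circ(\CC_v)$, and it is
$O(\gamma_v)$ off the discs. On $\Delta_{b,v}\smallsetminus\{b\}$ it
differs from
\begin{equation}\label{eqn:u}
  u_v=\tilde\eta_v+\sum_{n\ge0}\beta^{-n-1}\tilde\psi_v(P_n)
\end{equation}
by a function that is continuous on $\Delta_{b,v}$ and is $O(\gamma_v)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:admissible} the series converge locally uniformly on
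$B^\circ(\CC_v)$, and for fixed~$t$ only finitely many places contribute.
The first two assertions follow by writing the limit~\eqref{eqn:def} as a
telescoping sum, over~$k$ and over~$K(t)$ respectively. The others follow
from Lemmas~\ref{lemma:discs}(c) and~\ref{lemma:admissible}.
\end{proof}

\section{A bound for the germ of an iterate}
\label{section:growth}

The result of this section is the version for germs of the growth
estimate~\cite[Theorem~1]{KS}.

\begin{proposition}\label{proposition:growth}
Let $\Lambda>\delta_f$ and $b\in S$. The discs can be chosen so that each
$P_n$ has a coordinate vector $W_n\in\Ocal_{B,b}^{N+1}$, with
$W_n(b)\ne0$, that is analytic on every~$\Delta_{b,v}$ and satisfies
\[
  \log\|W_n\|_v\le C\gamma_v\Lambda^n\quad\text{on $\Delta_{b,v}$.}
\]
\end{proposition}

\begin{proof}
Let $H$ be the hyperplane class. Since $\Lambda>\delta_f$, the class
$\Lambda^{-m}(f^m)^*H$ tends to~$0$ in $\NS(X_{\bar k})_\RR$. Hence for
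large~$m$ and $e=\lfloor\Lambda^m\rfloor$, the class
\[
  eH-(f^m)^*H-K_X-(\dim X+1)H
\]
is ample. By Kodaira vanishing and Castelnuovo--Mumford regularity, the
sum of $K_X+(\dim X+1)H$ and an ample class is globally
generated~\cite[Section~1.8]{Laz}. So $eH-(f^m)^*H$ is generated by
sections $\tau_1,\dots,\tau_J$. We fix~$m$, taking it so large that
$e\ge2$ and all sections of~$\Ocal_X(e)$ are given by forms.

The tuples
\[
  F^{(j)}=\bigl(\tau_j\cdot(f^m)^*x_0,\dots,\tau_j\cdot(f^m)^*x_N\bigr)
\]
consist of forms of degree~$e$. Each represents~$f^m$ wherever it does not
vanish, and together they have no common zero on~$X$. We scale them to
have coefficients in~$\Ocal_{B,b}$. By the Nullstellensatz there is an
integer~$q$ such that
\[
  \min_j\ord_bF^{(j)}(W)\le q
\]
for every coordinate vector~$W$ of a point of~$X(k)$ with $\ord_bW=0$.

Choose $W_0,\dots,W_{m-1}$ of order~$0$ at~$b$. Put their entries, and the
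coefficients of the~$F^{(j)}$, into~$\Fcal_b$. Given~$W_n$, choose~$j$
with $q_n=\ord_bF^{(j)}(W_n)\le q$, and set
\[
  W_{n+m}=z^{-q_n}F^{(j)}(W_n).
\]
This vector is analytic on each~$\Delta_{b,v}$. By the maximum principle,
the division by~$z^{q_n}$ raises the supremum of the log norm by at
most~$q\gamma_v$. Thus the numbers
$A_n=\sup_{\Delta_{b,v}}\log\|W_n\|_v$ satisfy
\[
  A_{n+m}\le eA_n+C\gamma_v.
\]
Since $2\le e\le\Lambda^m$, induction gives the stated bound.
\end{proof}

\section{An error estimate for arbitrary eigenclasses}
\label{section:general}

We now prove Theorem~\ref{theorem:general}. First we record where the
eigenvalues on $\Pic^0$ lie.

\begin{lemma}\label{lemma:pic0}
If $\beta>\sqrt{\delta_f}$, then $f^*-\beta$ is invertible on
$\Pic^0(X)_\RR$. Consequently every eigenclass has $\beta\le\delta_f$.
\end{lemma}

\begin{proof}
Embed $k$ in~$\CC$. The characteristic polynomial of~$f^*$ on
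$H^1(X(\CC),\QQ)$ annihilates the induced endomorphism of the Picard
variety. So it suffices to show that its roots have absolute value at
most~$\sqrt{\delta_f}$. Let $\omega\ne0$ be a holomorphic $1$-form with
$f^*\omega=\zeta\omega$. The form $i\omega\wedge\bar\omega$ is
non-negative and is dominated by a multiple of a K\"ahler form in the
class~$H$. Pulling back by~$f^n$ and integrating against $H^{\dim X-1}$
gives
\[
  |\zeta|^{2n}\ll(f^n)^*H\cdot H^{\dim X-1},
\]
whence $|\zeta|^2\le\delta_f$.

An eigenclass with $\beta>\delta_f$ would be numerically trivial, and so
would be zero by the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:general}$]
Fix $\Lambda>\delta_f$, so that also $\Lambda>\beta$. Fix $b\in S$. The
main step is the following comparison between the terms
of~\eqref{eqn:u} and numbers that do not depend on~$t$.

\begin{lemma}\label{lemma:min}
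There are numbers $\sigma_{n,v}\ge0$ with
$\sum_vn_v\sigma_{n,v}\le C\Lambda^n$ such that
\[
  \bigl|\tilde\psi_v(P_n)\bigr|\le C\min\{s,\sigma_{n,v}\}
  \quad\text{on $\Delta_{b,v}\smallsetminus\{b\}$.}
\]
\end{lemma}

\begin{proof}
We may treat one frame~$\Phi$ at a time and add the resulting numbers.
Multiplying $\Phi$ by a power of~$z$ does not change~$\tilde\ell_\Phi$, so
we assume that its coefficients lie in~$\Fcal_b$. Take $W_n$ from
Proposition~\ref{proposition:growth}, and put
\[
  Y_n=z^{-p_n}\Phi(W_n),\qquad p_n=\ord_b\Phi(W_n).
\]
The $p_n$ are bounded, by Lemma~\ref{lemma:admissible}(a). Hence there is
a constant $C_0\ge1$ such that $\log\|W_n\|_v$ and $\log\|Y_n\|_v$ are
both at most $A=C_0\gamma_v\Lambda^n$ on~$\Delta_{b,v}$. Define
\[
  \sigma_{n,v}=4A-\log\|W_n(b)\|_v-\log\|Y_n(b)\|_v.
\]
Then $\sigma_{n,v}\ge2A\ge2\gamma_v$, and both logarithms have absolute
value at most~$\sigma_{n,v}$. The vectors $W_n(b)$ and $Y_n(b)$ are
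non-zero and defined over~$K$, so their heights are non-negative. This
gives $\sum_vn_v\sigma_{n,v}\le C\Lambda^n$.

The bound $O(s)$ is Lemma~\ref{lemma:admissible}(c). It remains to prove
the bound $O(\sigma_{n,v})$ at points where $s>\sigma_{n,v}$. At such a
point $s>3A-\log\|W_n(b)\|_v$, and the Schwarz lemma gives
\[
  \|W_n-W_n(b)\|_v\le2e^{A+\gamma_v-s}<2e^{-\gamma_v}\|W_n(b)\|_v,
\]
where the factor~$2$ can be omitted if $v$ is non-archimedean. Since
$\gamma_v\ge2$ when $v$ is archimedean, in both cases $W_n$ is non-zero at
our point and
\[
  \log\|W_n\|_v=\log\|W_n(b)\|_v+O(\gamma_v)=O(\sigma_{n,v}).
\]
The same holds for~$Y_n$, and we conclude by~\eqref{eqn:tilde}.
\end{proof}

We return to the proof of the theorem. Let $t\in B^\circ(\Kbar)$ and write
$h=h_B^+(t)$. Extend $s$ and $\tilde\psi_v(P_n)$ by zero outside
$\Delta_{b,v}$. Lemma~\ref{lemma:discs}(c) gives
\[
  \Sigma(s)(t)=\Sigma(\lambda_b)(t)+O(1)\ll h.
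\]
So Lemma~\ref{lemma:min} yields
\[
  \Sigma\bigl(|\tilde\psi(P_n)|\bigr)(t)\ll\min\{h,\Lambda^n\}.
\]
Choose $n_0$ with $\Lambda^{n_0}\le h<\Lambda^{n_0+1}$. Summing over
$b\in S$ and using Proposition~\ref{proposition:telescope}, we find that
\begin{align*}
  \bigl|\hhat_t(P_t)-h_E(t)\bigr|
  &\ll1+\sum_{n\le n_0}(\Lambda/\beta)^n+h\sum_{n>n_0}\beta^{-n}\\
  &\ll h^{1-\log\beta/\log\Lambda}.
\end{align*}
The divisor~$E$ does not depend on~$\Lambda$, and $\Lambda$ may be taken
arbitrarily close to~$\delta_f$. This proves
Theorem~\ref{theorem:general}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{corollary:KS}$]
We use N\'eron's estimate, which says that the height attached to an
algebraically trivial class is $O(\sqrt{h^+})$ for any ample height~$h$;
see~\cite[Theorem~B.5.9]{HS}.

By Lemma~\ref{lemma:pic0}, there is a class $Z\in\Pic^0(X)_\RR$ with
$(f^*-\beta)Z=f^*D-\beta D$. Thus $D-Z$ is either zero or an eigenclass.
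The dynamical degree is computed by the intersection numbers
$(f^n)^*H\cdot H^{\dim X-1}$, so $\delta_{f_t}=\delta_f$ for
$t\in B^\circ$. N\'eron's estimate and~\cite[Theorem~1]{KS}, applied to
the morphism~$f_t$, give
\[
  \bigl|h_{Z_t}\bigl(f_t^n(P_t)\bigr)\bigr|\ll_t(\delta_f+\epsilon)^{n/2}.
\]
For small~$\epsilon$ this is $o(\beta^n)$, and the same argument works
over~$k$. Hence $D$ and $D-Z$ have the same canonical heights.

If $D-Z=0$, there is nothing more to prove. Otherwise we apply
Theorem~\ref{theorem:general} to $D-Z$, noting that
$1-\log\beta/\log\delta_f<\frac12$. Finally, N\'eron's estimate on~$B$
gives $h_E=(\deg E)h_B+O\bigl(\sqrt{h_B^+}\bigr)$.
\end{proof}

\section{A Harnack inequality for limits of potentials}
\label{section:harnack}

This section is purely local. We fix a place~$v$, drop it from the
notation, and work on the disc
$\Delta=\{z\in\CC_v:|z|<e^{-\gamma}\}$. Here $\gamma\ge0$, and
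$\gamma\ge2$ if $v$ is archimedean. We also fix positive reals
$r_1,\dots,r_I$ and positive integers $d_1,\dots,d_I$. By a
\emph{potential} we mean a function
\[
  g=\text{constant}+\sum_{i=1}^Ir_i\log\|W_i\|,
\]
where each $W_i:\Delta\to\CC_v^{d_i}\smallsetminus\{0\}$ is analytic.

Let $W$ be an analytic vector, and suppose that the closed disc
$|z-z_0|\le e^{-\tau}$ lies in~$\Delta$. If $v$ is archimedean, we let
$m(W;\tau)$ be the average of $\log\|W\|$ over its boundary circle. If
$v$ is non-archimedean, we write $W=\sum w_j(z-z_0)^j$ and put
\[
  m(W;\tau)=\max_j\bigl(\log\|w_j\|-j\tau\bigr).
\]
In both cases $m(W;\tau)$ is convex and non-increasing in~$\tau$.

In the non-archimedean case, suppose that $e^{-\tau}\in|\CC_v^*|$. Then
$\log\|W\|\le m(W;\tau)$ on the closed disc, with equality outside
finitely many open discs of the same radius. We call the points outside
those open discs \emph{general}. Finitely many vectors always have a
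common general point.

We extend $m$ linearly to potentials. Note that at every place a potential
attains its maximum over a closed disc on the boundary circle.

The next lemma reflects the fact that zeros are counted by integers. Its
proof is in Appendix~\ref{appendix}.

\begin{lemma}\label{lemma:integer}
Let $W$ be an analytic vector with $d$ entries and $W(z_0)\ne0$. There is
a constant $c\ge0$, depending only on~$d$, and which can be taken to
be~$0$ if $v$ is non-archimedean, such that for every $T>0$,
\[
  m(W;\tau)-m(W;\tau+T)\le\frac T2-c
\]
implies
\[
  m(W;\tau+T)\le\log\|W(z_0)\|+c.
\]
\end{lemma}

\begin{proposition}\label{proposition:harnack}
Let $\beta>1$, let $g_0,g_1,\dots$ be potentials, and let $u$ be a
function on $\Delta\smallsetminus\{0\}$. Suppose that for all $n\ge0$ and
$z\ne0$,
\begin{equation}\label{eqn:approx}
  |u(z)|\le C_1\log\frac1{|z|}\quad\text{and}\quad
  \bigl|g_n(z)-\beta^nu(z)\bigr|\le C_1\log\frac1{|z|}.
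\end{equation}
Put $u^*=\limsup_{z\to0}u(z)$.
\begin{enumerate}
\item[(a)] We have $\beta^{-n}g_n\le2C_1\gamma$ and $u\le2C_1\gamma$, and
  \[
    u^*\ge\limsup_{n\to\infty}\beta^{-n}g_n(0).
  \]
\item[(b)] Let $z_0\ne0$ satisfy $s=-\log|z_0|>4\gamma$, and let $U$ be
  the supremum of~$u$ on $0<|z|\le e^{-s/4}$. Then
  \[
    U-u(z_0)\le C_2(U-u^*),
  \]
  where $C_2$ depends only on $C_1$, $\beta$, the $r_i$, and the~$d_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a)\enspace For a radius $R<e^{-\gamma}$ in $|\CC_v^*|$, the maximum
principle and~\eqref{eqn:approx} give
\[
  \sup_{|z|\le R}\beta^{-n}g_n
  \le\sup_{|z|=R}u+\beta^{-n}C_1\log\frac1R\le2C_1\log\frac1R.
\]
Letting $R\to e^{-\gamma}$ proves the upper bounds, since
$u=\lim\beta^{-n}g_n$. For the last assertion, evaluate at $z=0$, let
$n\to\infty$, and then let $R\to0$.

\smallskip
(b)\enspace We may assume that $u^*$ is finite. Take any $\kappa>U-u^*$;
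in particular $\kappa>0$. We will show that $U-u(z_0)\le C_2\kappa$.

All means are centered at~$z_0$, and $\tau$ runs over the rational
multiples of~$s$ with $\tau\ge s/2$. The corresponding closed discs lie in
$|z|\le e^{-s/4}$. In the archimedean case this uses $s>8$. Write
$m_n(\tau)=m(g_n;\tau)$.

If $v$ is archimedean, the average of $-\log|z|$ over any of our circles
is at most~$s$. If $v$ is non-archimedean, then $-\log|z|\le s$ at a
general point of the circle. So in both cases~\eqref{eqn:approx} shows
that $\beta^{-n}m_n$ converges to a convex non-increasing function~$m$,
with
\begin{equation}\label{eqn:means}
  \bigl|m_n(\tau)-\beta^nm(\tau)\bigr|\le C_1s
  \quad\text{and}\quad m(\tau)\le U.
\end{equation}
In the archimedean case $m(\tau)$ is simply the average of~$u$.

We claim that
\begin{equation}\label{eqn:lower}
  m(3s/4)\ge U-3\kappa.
\end{equation}
Pick $z_1$ with $0<|z_1|\le|z_0|$ and $u(z_1)>U-\kappa$. If $v$ is
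non-archimedean, then $g_n(z_1)\le m_n(3s/4)$, and the claim follows in
the limit. If $v$ is archimedean, then
$|z_1-z_0|\le2e^{-s}\le\frac12e^{-3s/4}$. So the Poisson kernel at~$z_1$
for the circle of radius~$e^{-3s/4}$ is at least~$\frac13$. The Poisson
inequality for the subharmonic functions~$g_n$ passes to the limit, and
since $U-u\ge0$ on the circle, it gives
\[
  \kappa>U-u(z_1)\ge\tfrac13\bigl(U-m(3s/4)\bigr).
\]
This proves~\eqref{eqn:lower}.

Thus $m$ drops by at most $3\kappa$ between $s/2$ and~$3s/4$. By
convexity, beyond $3s/4$ it decreases at rate at most
\[
  \mu=12\kappa/s.
\]
Let $r=\min r_i$. If $\mu>r/4$, then $s<48\kappa/r$, and (a)
and~\eqref{eqn:approx} give
\[
  U-u(z_0)\le2C_1\gamma+C_1s\le2C_1s\le96C_1\kappa/r,
\]
as required. Otherwise, let $n\ge0$ be the largest integer with
$\beta^n\mu\le r/4$. By maximality,
\begin{equation}\label{eqn:n}
  \beta^{-n}s\le48\beta\kappa/r.
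\end{equation}

Let $c$ be the largest of the archimedean constants of
Lemma~\ref{lemma:integer} for $d_1,\dots,d_I$. At either kind of place,
the constants of that lemma are at most~$cs$. Fix an integer
$A>4(2C_1/r+c)$ and put $T=As$. By~\eqref{eqn:means},
\[
  m_n(s)-m_n(s+T)\le\beta^n\mu T+2C_1s\le rT/4+2C_1s.
\]
Write $g_n=\text{constant}+\sum r_i\log\|W_i\|$. Each $m(W_i;\cdot)$ is
non-increasing and each $r_i$ is at least~$r$, so for every~$i$ we have
\[
  m(W_i;s)-m(W_i;s+T)\le\frac T4+\frac{2C_1s}r\le\frac T2-cs.
\]
Applying Lemma~\ref{lemma:integer} to each~$W_i$ gives
\[
  m_n(s+T)\le g_n(z_0)+cs\sum r_i.
\]
Put $C_3=2C_1+c\sum r_i$. Then
\begin{align*}
  u(z_0)&\ge m(s+T)-C_3\beta^{-n}s
     &&\text{by \eqref{eqn:approx} and \eqref{eqn:means},}\\
  &\ge U-3\kappa-\mu(A+1)s-C_3\beta^{-n}s
     &&\text{by \eqref{eqn:lower},}\\
  &\ge U-\bigl(3+12(A+1)+48\beta C_3/r\bigr)\kappa
     &&\text{by \eqref{eqn:n}.}
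\end{align*}
Letting $\kappa$ decrease to $U-u^*$ completes the proof.
\end{proof}

\section{A criterion for bounded error}
\label{section:criterion}

The potentials to which we apply Proposition~\ref{proposition:harnack}
cannot come from~$D$ alone, since $D$ need not be a positive combination
of classes with sections. We supply them by adding a contracted class.

\begin{theorem}\label{theorem:criterion}
Let $D$ be an eigenclass. Suppose that there is a class
$D'\in\Pic(X)_\RR$ with $f^*D'=\beta'D'$ and $|\beta'|<1$ such that
\[
  D+D'=\sum_{i=1}^Ir_iM_i,
\]
where the $r_i$ are positive and the $M_i$ are globally generated line
bundles. Then for every $P\in X(k)$, each function~$V_v$ of
Section~$\ref{section:local}$ extends continuously to $B(\CC_v)$, and
\[
  \sum_{v\in M_K}n_v\sup|V_v|<\infty.
\]
In particular, $\hhat_t(P_t)=h_E(t)+O(1)$.
\end{theorem}

\begin{proof}
Fix $b\in S$. By Proposition~\ref{proposition:telescope}, it suffices to
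show that the functions~$u_v$ of~\eqref{eqn:u} extend continuously to~$b$
and that $\sum n_v\sup|u_v|$ is finite.

Recall that we attached $\psi$ and~$\eta$ to a presentation
$D=\sum a_iL_i$. For $Q\in X(k)$ write
$\Gamma(Q)=\sum a_i\log\|\bfs_i(Q)\|$, which is defined up to~$\sim$. By
construction,
\[
  \Gamma(P)\sim\eta\quad\text{and}\quad
  \Gamma(P_{n+1})\sim\beta\,\Gamma(P_n)+\psi(P_n).
\]
Define $\Gamma'$, $\psi'$, and~$\eta'$ in the same way for~$D'$. Let
$\bfm_i$ be a tuple generating~$M_i$. Lemma~\ref{lemma:relation} provides
an admissible~$\psi''$ with
\[
  \sum_ir_i\log\|\bfm_i(Q)\|\sim\Gamma(Q)+\Gamma'(Q)+\psi''(Q).
\]
We define continuous functions on $\Delta_{b,v}$ by
\begin{align*}
  y_{0,v}&=\tilde\eta_v,
    &y_{n+1,v}&=\beta\,y_{n,v}+\tilde\psi_v(P_n),\\
  y'_{0,v}&=\tilde\eta'_v,
    &y'_{n+1,v}&=\beta'y'_{n,v}+\tilde\psi'_v(P_n),
\end{align*}
and we put
\[
  g_{n,v}=y_{n,v}+y'_{n,v}+\tilde\psi''_v(P_n).
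\]

All of the terms with a tilde are $O(s)$. Hence $u_v=O(s)$, and
\[
  y_{n,v}-\beta^nu_v=-\sum_{j\ge n}\beta^{n-j-1}\tilde\psi_v(P_j)=O(s).
\]
Because $|\beta'|<1$, we also have $y'_{n,v}=O(s)$, uniformly in~$n$.
Therefore $u_v$ and the~$g_{n,v}$ satisfy~\eqref{eqn:approx} with a
constant~$C_1$ that is independent of~$v$.

Since $s=-\log|z|$ is principal, induction gives $y_n\sim\Gamma(P_n)$ and
$y_n'\sim\Gamma'(P_n)$. So for each~$n$ there are vectors~$A_i$ over~$k$,
functions $\phi_j\in k^*$, and real numbers~$c_j$, all independent of~$v$,
such that
\begin{equation}\label{eqn:gn}
  g_{n,v}=\sum_ir_i\log\|A_i\|_v+\sum_jc_j\log|\phi_j|_v
\end{equation}
outside a finite set. Here $A_i$ represents $\bfm_i(P_n)$, so its length
does not depend on~$n$. We draw two consequences.

First, $g_{n,v}$ is a potential. On~$\Delta_{b,v}$, each $A_i$ and
each~$\phi_j$ is the product of a rational function of~$z$, with all of
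its finite zeros and poles in the disc, and a nowhere vanishing analytic
vector or function. The rational factors contribute a sum
$\sum_ac_a\log|z-a|_v$ to~\eqref{eqn:gn}. Every $c_a$ is zero, because
$g_{n,v}$ is continuous. What remains of the second sum is constant if $v$
is non-archimedean. If $v$ is archimedean, it is harmonic, so it equals
$r_1\log|e^\omega|$ for a holomorphic function~$\omega$, and we absorb
$e^\omega$ into the first vector.

Second, we have
\begin{equation}\label{eqn:product}
  \sum_vn_v\,g_{n,v}(b)\ge0.
\end{equation}
To see this, divide each $A_i$ and~$\phi_j$ by the power of~$z$ that gives
it order~$0$ at~$b$. By continuity at~$b$, this does not change the right
side of~\eqref{eqn:gn}. Now evaluate at~$b$ and sum over~$v$. The
$\phi_j$ contribute nothing, by the product formula, and the $A_i$
contribute $\sum r_ih\bigl(A_i(b)\bigr)\ge0$.

Put $\kappa_v=2C_1\gamma_v-u_v^*$. By
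Proposition~\ref{proposition:harnack}(a), the numbers
$2C_1\gamma_v-\beta^{-n}g_{n,v}(b)$ are non-negative, and
\[
  0\le\kappa_v\le\liminf_{n\to\infty}
     \bigl(2C_1\gamma_v-\beta^{-n}g_{n,v}(b)\bigr).
\]
Fatou's lemma and~\eqref{eqn:product} now give
\begin{equation}\label{eqn:kappa}
  \sum_vn_v\kappa_v\le2C_1\sum_vn_v\gamma_v<\infty.
\end{equation}
In particular, every $u_v^*$ is finite.

As $z_0\to0$, the number~$U$ in Proposition~\ref{proposition:harnack}(b)
tends to~$u_v^*$. That proposition then shows that $u_v(z_0)\to u_v^*$, so
$u_v$ extends continuously to~$b$. Further, we always have
$u_v^*\le U\le2C_1\gamma_v$. So where $s>4\gamma_v$ we get
\[
  -(C_2+1)\kappa_v\le u_v\le2C_1\gamma_v,
\]
while where $s\le4\gamma_v$ we have $|u_v|\le4C_1\gamma_v$. Hence
$\sup|u_v|\le C(\kappa_v+\gamma_v)$, and~\eqref{eqn:kappa} finishes the
proof.
\end{proof}

\section{Some Instances of Question~\ref{question:CS}}
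\label{section:instances}

\begin{proof}[Proof of Theorem~$\ref{theorem:K3}$]
In each case $H^1(X,\Ocal_X)=0$, so $\Pic(X)_\RR$ is a subspace of
$\NS(X_{\bar k})_\RR$. The latter carries an $f^*$-invariant quadratic
form~$q$ of signature $(1,\rho-1)$, where $\rho$ is its dimension. It is
the intersection form for a surface and the Beauville--Bogomolov form for
a hyperk\"ahler variety.

An isometry of such a form that preserves the positive cone and has
spectral radius $\delta_f>1$ has simple eigenvalues $\delta_f^{\pm1}$, and
all of its other eigenvalues lie on the unit circle;
cf.~\cite{Kaw,Og}. For an ample class $H\in\Pic(X)$, the limits
\[
  D^\pm=\lim_{n\to\infty}\delta_f^{-n}(f^{\pm n})^*H\in\Pic(X)_\RR
\]
are non-zero, nef, and isotropic, and they satisfy
$f^*D^\pm=\delta_f^{\pm1}D^\pm$. Every eigenclass is a real multiple
of~$D^+$. Our assertion is linear in~$D$, so we may take $D=D^+$. We have
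\[
  q(D^++D^-)=2q(D^+,D^-)>0,
\]
so $D^++D^-$ is nef and big. In case~(b) this uses the Fujiki relation,
by which the top self-intersection of a class is a positive multiple of a
power of its $q$-value.

In cases (a) and~(b), the canonical class is numerically trivial. The base
point free theorem for real divisors~\cite[Theorem~3.9.1]{BCHM} says, for
a smooth projective variety, that a nef real divisor~$L$ is semiample if
$aL-K_X$ is nef and big for some $a>0$. Hence $D^++D^-$ is semiample.

In case~(c), the Hodge index theorem shows that only finitely many
irreducible curves are orthogonal to $D^++D^-$. These are exactly the
curves orthogonal to both $D^+$ and~$D^-$, so $f$ permutes them. By
hypothesis there are none. The Nakai criterion for real
divisors~\cite[Theorem~2.3.18]{Laz} then shows that $D^++D^-$ is ample.

In all cases, therefore, $D^++D^-$ is a positive real combination of
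globally generated line bundles over a finite Galois extension of~$k$.
The tensor product of the conjugates of such a bundle descends to a
globally generated bundle on~$X$. Averaging over the Galois group thus
gives an expression of the same kind over~$k$. We conclude by applying
Theorem~\ref{theorem:criterion} with $D'=D^-$ and
$\beta'=\delta_f^{-1}$.
\end{proof}

Applying the theorem to $f^{-1}$ as well shows that each of Silverman's
heights $\hhat^+$, $\hhat^-$, and $\hhat^++\hhat^-$ varies as a Weil
height.

\begin{question}
Does Question~\ref{question:CS} have a positive answer for every nef
eigenclass with $\beta=\delta_f$? Our proof uses $|\beta'|<1$ to keep the
functions~$y'_{n,v}$ of size $O(s)$. A complementary eigenvalue on the
unit circle would give only $O(ns)$, and that is not enough for
Proposition~\ref{proposition:harnack}.
\end{question}

\appendix
\section{Proof of Lemma~\ref{lemma:integer}}
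\label{appendix}

Suppose first that $v$ is non-archimedean. Then $m(W;\cdot)$ is convex
and piecewise linear, with non-positive integer slopes. If its slope just
to the left of $\tau+T$ were non-zero, it would drop by at least~$T$ on
$[\tau,\tau+T]$. So that slope is zero, and
$m(W;\tau+T)=\log\|W(z_0)\|$.

Suppose now that $v$ is archimedean. Let $m_2$ be the mean formed with
the Euclidean norm $\|\cdot\|_2$, so that
$m\le m_2\le m+\frac12\log d$. Give the linear forms~$\ell$ of norm one
on~$\CC^d$ the unitarily invariant probability measure. There is a
constant $c_0\ge0$, depending only on~$d$, such that
\[
  \int\log|\ell(w)|\,d\ell=\log\|w\|_2-c_0\quad\text{for all $w\ne0$.}
\]
We take $c=2c_0+\log d$. Put
\[
  J_\ell=m(\ell W;\tau)-m(\ell W;\tau+T).
\]
By Jensen's formula $J_\ell\ge0$, and $J_\ell\ge T$ whenever $\ell W$ has
a zero in the closed disc of radius~$e^{-\tau-T}$. On the other hand, our
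hypothesis gives
\[
  \int J_\ell\,d\ell=m_2(W;\tau)-m_2(W;\tau+T)\le T/2.
\]
So the set of~$\ell$ for which $\ell W$ has no zero in that disc has
measure at least~$\frac12$.

The function $m_2(W;\tau+T)-m(\ell W;\tau+T)$ of~$\ell$ is non-negative
and has integral~$c_0$. Hence it is at most~$2c_0$ for some~$\ell$ in this
set. For that~$\ell$, the function $\log|\ell W|$ is harmonic on the disc,
and therefore
\[
  m(W;\tau+T)\le\log|\ell W(z_0)|+2c_0\le\log\|W(z_0)\|+c.\qed
\]

\end{document}
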